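\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diver}{div}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{condition}{Condition}
\newtheorem{remark}{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}
\title{Two-body operator in the mass center frame and the fundamental gap of convex domains in positive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We estimate the gap between the first two Dirichlet eigenvalues of a convex domain of diameter $D$ in an arbitrary closed manifold $M$ of positive sectional curvature. The gap is at least $c(M)(D^{-2}+\sqrt{\lambda_1})$, and it exceeds $3\pi^2/D^2$ whenever the inradius is small. In dimensions three and higher, neither the dependence on $M$ nor the smallness assumption can be removed. We also show that the first eigenfunction need not be log-concave in complex, quaternionic and Cayley projective spaces.
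\end{abstract}

\section{Introduction}\label{intro}

This paper applies the mass center description of the two-body problem to the fundamental gap problem on Riemannian manifolds.

Let $M$ be a closed connected Riemannian manifold of dimension $n\ge2$. A nonempty open set $\Omega\subset M$ is called a \emph{convex domain} if any two of its points are joined by a unique minimizing geodesic of $M$, and this geodesic lies in $\Omega$. Denote by $D$ the diameter of $\Omega$, by $\lambda_1<\lambda_2$ its first Dirichlet eigenvalues, and by $\Gamma(\Omega)=\lambda_2-\lambda_1$ its fundamental gap.

Andrews and Clutterbuck \cite{AC} proved the conjectured bound $\Gamma\ge3\pi^2/D^2$ in Euclidean space. It also holds on round spheres \cite{SWW,HW,DSW}. In contrast, $D^2\Gamma$ can be arbitrarily small in hyperbolic space \cite{BC}, and Khan and Nguyen \cite{KN} showed that a single tangent plane of negative curvature has the same effect. This leaves the question whether positive sectional curvature gives a lower bound for $D^2\Gamma$.

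The affirmative results known to us need additional assumptions. They concern surfaces with conditions on the derivatives of the curvature \cite{KNTW,KTW}, conformal deformations of space forms \cite{KST}, or domains with control on the boundary \cite{OSW}. For complex projective space, Cho \cite{Cho} recently studied domains with a lower bound on the principal curvatures, and concavity for other equations is treated in \cite{AL}.

We answer the question as follows. If $M$ has positive sectional curvature, there are constants $c,\Lambda>0$, depending only on $M$, such that every convex domain satisfies
\begin{equation}\label{main}
\Gamma(\Omega)\ge c\left(D^{-2}+\sqrt{\lambda_1}\right),\qquad
\Gamma(\Omega)>\frac{3\pi^2}{D^2}\quad\text{if }\lambda_1\ge\Lambda
\end{equation}
(Theorem \ref{Tmain}). The inequality $\lambda_1\ge\Lambda$ holds whenever the inradius is small enough, in particular for all domains of small diameter. For $n\ge3$ there is no positive lower bound for $D^2\Gamma$ common to all positively curved metrics (Theorem \ref{Tdep}). Thus both restrictions in (\ref{main}) are necessary in this generality. Our constants are not explicit, and we do not decide whether $3\pi^2/D^2$ is a lower bound for domains of large inradius in the particular case of projective spaces.

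Since \cite{SWYY}, the usual first step towards a gap estimate has been log-concavity of the first eigenfunction $u$, which in Euclidean space is due to Brascamp and Lieb \cite{BL}. This step is not available here: log-concavity fails already in $\mathbf P^2(\mathbb C)$ (Theorem \ref{Tlog}). We replace it by a two-point inequality with a defect proportional to $1-\log u$, where $\max u=1$.

The starting point is Shchepetilov's treatment of the two-body Hamiltonian on two-point homogeneous spaces \cite{Sh}. There a pair of particles is described by its separation and by a frame at its mass center, and the Hamiltonian is written through the radial derivative and vector fields commuting with it. We use the same description, with the frame bundle in place of the isometry group. After radial differentiation of the two-body equation, the only large curvature term is a sum of one-body terms. It has no pointwise sign, but it has a sign on average, and it can be removed by a corrector.

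The two-point maximum principles follow \cite{AC}, in the elliptic form of \cite{Ni}. The addition of a corrector is modelled on the perturbed test function method \cite{Ev}, and our corrector is built from a landscape function in the sense of \cite{FM}.

The plan is the following. Section \ref{convex} collects facts on convex domains. The two-body operator is constructed in section \ref{frame} and the correctors in section \ref{corr}. They are combined in section \ref{twopoint}. The gap is estimated for small diameters in section \ref{small} and in general in section \ref{general}. The two counterexamples are given in section \ref{limits}.

\section{Convex domains and their ground states}\label{convex}

Until section \ref{limits}, $M$ is fixed and has positive sectional curvature. The letters $c,C$ denote positive constants depending only on $M$, and $\lambda=\lambda_1(\Omega)$.

We use two results of Cheeger and Gromoll \cite[Section 1]{CG}. First, a closed connected locally convex set with interior points is a manifold with boundary, its interior is connected and dense, and it has a supporting half-space at each boundary point. Second, the function $d=\dist(\cdot,\partial\Omega)$ is concave in a convex domain $\Omega$. Hence $\Delta d\le0$ in the sense of distributions, and
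\begin{equation}\label{dpower}
-\Delta d^{\alpha}\ge\alpha(1-\alpha)d^{\alpha-2},\qquad0<\alpha<1.
\end{equation}
The case $\alpha=1/2$ gives Hardy's inequality. Comparing also with an inscribed ball, we have
\begin{equation}\label{hardy}
\int\frac{\zeta^2}{d^2}\le4\int|\nabla\zeta|^2\quad(\zeta\in H^1_0(\Omega)),\qquad
\frac14\le\lambda\max d^2\le C .
\end{equation}
In particular $\lambda\ge cD^{-2}$.

\begin{lemma}\label{Llimit}
Let $\Omega_j$ be convex domains in $(M,a_j^2g)$, where either $a_j=1$ or $a_j\to\infty$. Suppose that their diameters and first eigenvalues are bounded. Along a subsequence, their closures converge in the Hausdorff sense to the closure of a connected Lipschitz domain $\Omega_\infty$. In the second case the limit is taken in normal coordinates and is a convex domain in $\mathbb R^n$. The normalized first eigenfunctions converge in $L^2$, and $\Gamma(\Omega_\infty)\le\liminf\Gamma(\Omega_j)$.
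\end{lemma}

\begin{proof}
A Hausdorff limit is connected and locally convex, and it contains a ball by (\ref{hardy}). Its interior $\Omega_\infty$ is therefore connected and, by local convexity, Lipschitz. A limit of boundary points of $\Omega_j$ has a supporting half-space, so it is not in $\Omega_\infty$. Hence each compact subset of $\Omega_\infty$ lies in $\Omega_j$ for large $j$.

Extend the normalized eigenfunctions by zero. Those with bounded eigenvalues subconverge, weakly in $H^1$ and strongly in $L^2$, to orthonormal Dirichlet eigenfunctions of $\Omega_\infty$. The limit of the first ones is nonnegative, so it is the first eigenfunction. If the second eigenvalues have a finite limit, that limit is at least $\lambda_2(\Omega_\infty)$.
\end{proof}

Let $D_0$ be a small constant, to be decreased several times. In particular, squared distance functions have positive definite Hessian on sets of diameter at most $D_0$.

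\begin{definition}
A domain is \emph{regular} if it has the form $\{\varrho<0\}\Subset\Omega'$, where $\Omega'$ is a convex domain of diameter at most $D_0$ and $\varrho\in C^\infty(\Omega')$ has positive definite Hessian.
\end{definition}

Every convex domain of diameter at most $D_0$ is exhausted by relatively compact regular domains. Indeed, $-d+\delta\dist^2(\cdot,o)$ is strictly convex for $o\in\Omega$ and $\delta>0$. By \cite{GW} it is a locally uniform limit of smooth functions with positive definite Hessian, and we take their sublevel sets. Eigenvalues converge under exhaustion.

Let $\Omega$ be regular, and let $u>0$ be its first eigenfunction, normalized by $\max u=u(x_0)=1$. Put
$$
w=\log u,\quad\varphi=1-w,\quad U=\frac{\nabla^2u}{u}=\nabla^2w+dw\otimes dw,\quad\cL=\Delta+2\nabla w\cdot\nabla .
$$
Then
\begin{equation}\label{weq}
\Delta w+|\nabla w|^2=-\lambda,\qquad\cL\varphi=\lambda-|\nabla w|^2 .
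\end{equation}
On $\partial\Omega$ we have $\nabla u\ne0$, and $\nabla^2u$ is negative definite on tangent vectors. This gives the familiar bound
\begin{equation}\label{bdry}
\nabla^2w\le\left(C_\Omega-c_\Omega/d\right)g .
\end{equation}
Its constants depend on $\Omega$, but are locally uniform in smooth families of regular domains.

We shall work under the following assumption, which is verified in section \ref{twopoint}.

\begin{condition}\label{A}
$\nabla^2w\le2C_*\varphi\,g$ in $\Omega$.
\end{condition}

The constant $C_*=C_*(M)\ge1$ is fixed in Proposition \ref{Pmod}. Until then, the constants $c,C$ are independent of $C_*$, whereas $D_0$ may depend on it. We require $2C_*D_0\le1$.

\begin{lemma}\label{Lcond}
Under Condition \ref{A}, one has $\varphi\le\varphi(x)+\varphi(y)$ on the segment joining any $x,y\in\Omega$. With $r=\dist(\cdot,x_0)$, one also has
\begin{equation}\label{apriori}
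r\,\partial_r\varphi\ge\tfrac12\varphi-2,\quad
\varphi\le CD\sqrt{\lambda+|\nabla w|^2},\quad
|\nabla^2w|+|U|\le C(\lambda+|\nabla w|^2).
\end{equation}
\end{lemma}

\begin{proof}
On a segment of length $l$ we have $\varphi''\ge-a^2\varphi$, where $a^2=2C_*$ and $al\le1$. Sturm comparison gives
$$
\varphi(t)\le\frac{\varphi(0)\sin a(l-t)+\varphi(l)\sin at}{\sin al}.
$$
This proves the first statement. If the segment starts at $x_0$, then $\varphi(0)=1$, and comparing derivatives at $t=l$ gives the first inequality in (\ref{apriori}). Thus $\varphi\le4+2D|\nabla w|$, and the second one follows from $\lambda\ge cD^{-2}$. Consequently $2C_*\varphi\le\lambda+|\nabla w|^2$ for small $D_0$. This bounds the eigenvalues of $\nabla^2w$ from above, and their sum is known from (\ref{weq}).
\end{proof}

\section{Two-body operator in a moving frame}\label{frame}

Let $\cP$ be the bundle of orthonormal frames $(z;e_1,\dots,e_n)$ of $M$. Denote by $X_1,\dots,X_{n-1},L$ the horizontal lifts of $e_1,\dots,e_{n-1},e_n$. Let $Y_i$, $i<n$, be the vertical field that rotates $e_n$ towards $e_i$.

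A frame and a number $0<s<s_0$ determine two particles
$$
x=\gamma(-s),\qquad y=\gamma(s),\qquad\gamma(t)=\exp_z(te_n),
$$
with mass center $z$. Here $s_0$ is small and $D_0<s_0$. For a function $h$ on $M$ write $h^\pm=h(\gamma(\pm s))$. Let $h_j^\pm$ and $h_{ij}^\pm$ be the components of $\nabla h$ and $\nabla^2h$ at $\gamma(\pm s)$ in the parallel translated frame. The fields $X_i,Y_i,L$ commute with $\partial_s$, and
$$
Lh^\pm=h_n^\pm,\qquad\partial_sh^\pm=\pm h_n^\pm .
$$
In this section $O(s^k)$ means $s^k$ times a smooth function on $\cP\times[-s_0,s_0]$, and the indices $i,j$ run from $1$ to $n-1$.

Let $K(t)$ be the matrix of the Jacobi operator on $\dot\gamma(t)^\perp$, and let $K=K(0)>0$. Let $J,Z$ be the matrix solutions of the Jacobi equation with $J(0)=Z'(0)=I$ and $J'(0)=Z(0)=0$. Then
$$
X_jh^\pm=\sum_iJ_{ij}(\pm s)h_i^\pm,\qquad Y_jh^\pm=\sum_iZ_{ij}(\pm s)h_i^\pm .
$$
Using the even and odd parts of $J$ and $Z$, form the matrix
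$$
\mathbf M(s)=\begin{pmatrix}J_{\rm ev}&Z_{\rm ev}\\J_{\rm odd}/s&Z_{\rm odd}/s\end{pmatrix}
=\begin{pmatrix}I-\frac12s^2K+O(s^4)&O(s^4)\\O(s^2)&I+O(s^2)\end{pmatrix}.
$$
Define a row of vector fields by $(\xi,\eta)=(X,Y)\mathbf M^{-1}$. These fields are smooth and even in $s$, and
\begin{equation}\label{xieta}
\xi_ih^\pm=h_i^\pm,\qquad\eta_ih^\pm=\pm s\,h_i^\pm .
\end{equation}
Denoting the $s$-derivative by a dot, we have $(\dot\xi,\dot\eta)=-(\xi,\eta)\dot{\mathbf M}\mathbf M^{-1}$, that is,
\begin{equation}\label{dots}
\dot\xi_i=s\sum_jK_{ij}\xi_j+O(s^3)\xi+O(s)\eta,\qquad\dot\eta_i=O(s^3)\xi+O(s)\eta .
\end{equation}

A second differentiation also acts on the translated frame:
\begin{equation}\label{second}
\xi_ih_j^\pm=h_{ij}^\pm+\sum_{l=1}^nV_{ij}^l(\pm s)h_l^\pm,\qquad
\eta_ih_j^\pm=\pm s\,h_{ij}^\pm+\sum_{l=1}^nO(1)h_l^\pm .
\end{equation}
The same smooth functions $V^l_{ij}$ serve for both signs because $\xi_i$ is even in $s$. They vanish at $s=0$, where $\xi_i=X_i$ is horizontal. Put $V^l=\sum_iV^l_{ii}$ and
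$$
T=V^n_{\rm odd},\qquad V=V^n_{\rm ev}L+\sum_j\left(V^j_{\rm ev}\xi_j+s^{-1}V^j_{\rm odd}\eta_j\right).
$$
The operator $T\partial_s+V$ reproduces the first order part of $\sum\xi_i^2h^\pm$ for both signs. We have obtained the following.

\begin{proposition}\label{Pframe}
Let
\begin{align*}
\cD&=\partial_s^2+\sum_i\xi_i^2-T\partial_s-V,\\
\cQ(f_1,f_2)&=\frac12\Big(\partial_sf_1\,\partial_sf_2+Lf_1\,Lf_2+\sum_i\xi_if_1\,\xi_if_2+\frac1{s^2}\sum_i\eta_if_1\,\eta_if_2\Big).
\end{align*}
Here $T=O(s)$, and $V$ is a smooth family of vector fields on $\cP$, even in $s$. For functions $f,h$ on $M$,
$$
\cD h^\pm=(\Delta h)^\pm,\qquad\cQ(f^++f^-,h^\pm)=\langle\nabla f,\nabla h\rangle^\pm .
$$
\end{proposition}

\begin{remark}
On a compact two-point homogeneous space, $K(t)$ is constant. In an eigenbasis with eigenvalues $k_i^2$, we get $\xi_i=X_i/\cos k_is$ and $\eta_i=k_is\,Y_i/\sin k_is$. Up to normalization, $\cQ$ is then the kinetic form of \cite{Sh} for equal masses.
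\end{remark}

Now put
$$
W=w^++w^-,\qquad F=\partial_sW=\int_{-s}^s\nabla^2w(\dot\gamma,\dot\gamma)\,dt,\qquad\cA=\cD+2\cQ(W,\cdot).
$$
These are defined where $x,y\in\Omega$. Proposition \ref{Pframe} and (\ref{weq}) give
\begin{equation}\label{twobody}
\cD W+\cQ(W,W)=-2\lambda,\qquad\cA h^\pm=(\cL h)^\pm .
\end{equation}

\section{One-body correctors}\label{corr}

Differentiating (\ref{twobody}) in $s$ will produce the contraction of $U$ with the Jacobi operator. We first separate the dependence of this term on the frame.

The matrices of the tensors $\hat K=K+e_n\otimes e_n$ in orthonormal bases form a compact set of positive definite matrices. Choose finitely many positive definite matrices $K_a$ whose convex cone contains this set in its interior. Each interior point is a combination of the $K_a$ with strictly positive coefficients. By a partition of unity, these coefficients can be chosen to depend smoothly on the point.

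Fix the orthonormal frame field obtained by radial parallel translation from $x_0$. Regard each $K_a$ as a tensor field with constant components in this frame. Then
\begin{equation}\label{decomp}
\hat K=\sum_a\theta_aK_a(z),
\end{equation}
where the $\theta_a\ge c$ are functions on $\cP|_\Omega$. They are bounded by $C$ together with two derivatives, and $|\nabla K_a|\le C$. A colon will denote the full contraction of two tensors.

\begin{proposition}\label{Pcorr}
Under Condition \ref{A}, there are functions $G_a\in C^\infty(\Omega)$ such that
$$
0\le G_a\le C\varphi,\qquad\cL G_a+c|\nabla G_a|^2\le-2K_a:U-c\lambda .
$$
\end{proposition}

\begin{proof}
Put $\eps=\lambda^{-1/2}$. By (\ref{hardy}), $d\le C\eps$ and $\eps\le CD$. The Harnack inequality and interior estimates in the ball $B(x,d(x))$ therefore give $|\nabla w|\le C/d$ and $|U|\le C/d^2$. Using also (\ref{apriori}), fix $\tau=\tau(M)>0$ so small that
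\begin{equation}\label{tau}
2\tau K_a\le g,\qquad2\tau|K_a:U|\le\min\Big(\frac1{16d^2},\frac{\lambda+|\nabla w|^2}4\Big).
\end{equation}
Consider the operator $H=-\Delta-\lambda-2\tau K_a:U$. Its quadratic form $\mathfrak h$ is bounded on $H_0^1(\Omega)$ by (\ref{hardy}).

For $\zeta\in C_c^\infty(\Omega)$ put $E=\nabla\zeta-\zeta\nabla w$. Integration by parts gives
\begin{gather*}
\int\left(|\nabla\zeta|^2-\lambda\zeta^2\right)=\int|E|^2,\\
\int(K_a:U)\zeta^2=\int\left(K_a(E,E)-K_a(\nabla\zeta,\nabla\zeta)-\zeta^2\langle\diver K_a,\nabla w\rangle\right).
\end{gather*}
Since $|\nabla w|\le C\eps/d^2$, it follows from (\ref{tau}) and (\ref{hardy}) that
\begin{equation}\label{coercive}
\mathfrak h(\zeta)\ge2\tau\int K_a(\nabla\zeta,\nabla\zeta)-C\tau\eps\int|\nabla\zeta|^2\ge c\int|\nabla\zeta|^2\ge c\lambda\int\zeta^2 .
\end{equation}
Hence the equation $Hv_1=\lambda$ has a solution $v_1\in H_0^1(\Omega)$, smooth in $\Omega$. Testing with its negative part shows that $v_1\ge0$.

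We claim that $v_1\le C$. For $x_1\in\Omega$ let $\omega=\exp(-\delta\dist(\cdot,x_1)/\eps)$. Then
$$
c\lambda\|\omega v_1\|_2^2\le\mathfrak h(\omega v_1)=\lambda\int\omega^2v_1+\delta^2\lambda\|\omega v_1\|_2^2 .
$$
For small $\delta=\delta(M)$ this gives $\|\omega v_1\|_2\le C\|\omega\|_2\le C\eps^{n/2}$. Interior estimates on balls of radius $\eps/16$ now give $v_1\le C$ on $\{d\ge\eps/8\}$.

On $\{d<\eps/4\}$, the function $v_2=(d/\eps)^{3/4}\in H_0^1(\Omega)$ satisfies
$$
Hv_2\ge\Big(\frac3{16}-\frac1{16}-\frac1{16}\Big)\frac{v_2}{d^2}\ge\frac\lambda{16}
$$
by (\ref{dpower}) and (\ref{tau}). For large $C$, the function $(v_1-Cv_2)_+$ is thus supported in $\{d\le\eps/8\}$, and $\mathfrak h$ is nonpositive on it. It vanishes by (\ref{coercive}), which proves the claim.

Finally, (\ref{weq}) and (\ref{tau}) give
$$
H\sqrt u=\Big(\frac{|\nabla w|^2}4-\frac\lambda2-2\tau K_a:U\Big)\sqrt u\ge-\lambda .
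$$
So $v=\sqrt u+2v_1$ satisfies $u\le v\le C$ and $Hv\ge\lambda\ge c\lambda v$. The function $G_a=\tau^{-1}\log(v/u)$ has the required properties, because
$$
\tau\cL G_a+\tau^2|\nabla G_a|^2=\frac{\Delta v}v+\lambda=-2\tau K_a:U-\frac{Hv}v .\qedhere
$$
\end{proof}

\section{Two-point estimate for the ground state}\label{twopoint}

Introduce the operator $\cA'=\cA-2s\partial_s$ and the functions
\begin{gather*}
\Phi=\varphi^++\varphi^-,\qquad P=\lambda+|\nabla w|^2(x)+|\nabla w|^2(y),\\
\kappa^2=s^{-2}\sum_i(\eta_iW)^2,\qquad\cS=\sum_a\theta_a\big((K_a:U)^++(K_a:U)^-\big).
\end{gather*}
Under Condition \ref{A}, Lemma \ref{Lcond} gives $F\le4C_*s\Phi$ and
\begin{equation}\label{sizes}
2\le\Phi\le CD\sqrt P,\qquad|\cS|\le CP,\qquad\max(F,0)\,\Phi\le CDsP .
\end{equation}
In the last inequality we used $C_*D\le1$. In particular, each of $s$, $s\sqrt P$, $s\Phi\sqrt P$, $s\Phi^2$ and $s^2P$ is at most $CDsP$.

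\begin{lemma}\label{LF}
Under Condition \ref{A},
\begin{equation}\label{AF}
\cA'F\ge-2s\cS+\frac{\kappa^2}{2s}-C|F|-CDsP .
\end{equation}
\end{lemma}

\begin{proof}
Differentiate the first equation of (\ref{twobody}) in $s$:
\begin{multline*}
\cA F=-\sum_i(\dot\xi_i\xi_i+\xi_i\dot\xi_i)W-\sum_i\xi_iW\,\dot\xi_iW\\
-\frac1{s^2}\sum_i\eta_iW\,\dot\eta_iW+\frac{\kappa^2}s+\dot TF+\dot VW .
\end{multline*}
By (\ref{apriori}) and (\ref{xieta})--(\ref{second}),
\begin{align*}
\sum_i(\dot\xi_i\xi_i+\xi_i\dot\xi_i)W&\le2s\sum_{i,j}K_{ij}(w_{ij}^++w_{ij}^-)+Cs^2P+Cs\sqrt P,\\
\sum_i\xi_iW\,\dot\xi_iW&\le s\sum_{i,j}K_{ij}(w_i^++w_i^-)(w_j^++w_j^-)+Cs^2P\\
&\le2s\sum_{i,j}K_{ij}(w_i^+w_j^++w_i^-w_j^-)+Cs^2P,\\
\frac1{s^2}\sum_i\eta_iW\,\dot\eta_iW&\le Cs\kappa^2+Cs^2P .
\end{align*}
Also $|\dot VW|\le Cs\sqrt P$, since $V$ is even in $s$.

The terms containing $K$ add up to $2s\,K:(U^++U^-)$. We have $K:U^\pm\le\hat K:U^\pm-w_{nn}^\pm$ and $w_{nn}^++w_{nn}^-=\partial_sF$. The parallel translate of $K_a(z)$ differs from $K_a(\gamma(\pm s))$ by at most $Cs$. Hence (\ref{decomp}) gives
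$$
K:(U^++U^-)\le\cS-\partial_sF+CsP,
$$
and (\ref{AF}) follows.
\end{proof}

\begin{proposition}\label{Pmod}
There are constants $c_*,C_*,D_0>0$, depending only on $M$, with the following property. Every regular domain satisfies Condition \ref{A}. If moreover $\psi\in C^2[0,D/2]$ satisfies
\begin{equation}\label{psi}
\psi(0)=0,\qquad\psi'\le-C_*,\qquad\psi''+2\psi\psi'\le c_*\lambda s,
\end{equation}
then
\begin{equation}\label{modulus}
F\le2\psi(s)+C_*s\Phi .
\end{equation}
\end{proposition}

\begin{proof}
We first prove (\ref{modulus}) assuming Condition \ref{A}.

\emph{The barrier.} With $\eps=\lambda^{-1/2}$, let
$$
m(s)=\frac{\eps s}{s+\eps},\qquad b(s)=s-m(s)=\frac{s^2}{s+\eps}.
$$
Then $m\le\min(s,\eps)$, both $m'$ and $b'$ lie in $[0,1]$, $b'^2\le4b/\eps$, and $b''=-m''=2\eps^2(s+\eps)^{-3}$. Put
\begin{gather*}
\cG=\sum_a\theta_a(G_a^++G_a^-),\qquad\beta=N_1m+\sigma s,\qquad\ell=N_2m+N_3s,\\
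k=2\psi+\ell,\qquad B=k+b\cG+\beta\Phi .
\end{gather*}
The positive constants $\sigma,N_1,N_2,N_3$ are chosen below, independently of $C_*$. We then fix $C_*\ge N_2+N_3$ so large that $B\le2\psi+C_*s\Phi$. It suffices to prove $F\le B$.

For a function $f(s)$ and any function $\Psi$ we have
\begin{equation}\label{product}
\cA'(f\Psi)=f\cA\Psi+2(f'-sf)\partial_s\Psi+\big(f''+(F-T-2s)f'\big)\Psi .
\end{equation}

\emph{The term $b\cG$.} Let $\rho^2=\sum_a(|\nabla G_a|^2(x)+|\nabla G_a|^2(y))$. The $\theta_a$ do not depend on $s$, so $|\partial_s\cG|\le C\rho$ and $|\cA\theta_a|\le C(\sqrt P+\kappa/s)$. By (\ref{twobody}) and Proposition \ref{Pcorr},
$$
\cA\cG\le-2\cS-c_1\lambda-c\rho^2+C\rho+C\Phi(\sqrt P+\kappa/s)
$$
for some $c_1>0$. Insert this in (\ref{product}) with $f=b$.

The term $-cb\rho^2$ absorbs $Cb\rho$ and $2(b'-sb)\partial_s\cG$ at the cost of $C/\eps$, since $(b'-sb)^2\le Cb/\eps$. Next, $C\Phi\kappa\le\kappa^2/(2s)+Cs\Phi^2$. Since $0\le\cG\le C\Phi$, the term $(F-T-2s)b'\cG$ is at most $CDsP$ by (\ref{sizes}). Replacing $b$ by $s-m$, we obtain
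\begin{equation}\label{bG}
\cA'(b\cG)\le-2s\cS+\frac{\kappa^2}{2s}-c_1\lambda s+C_2(mP+|m''|\Phi)+\frac C\eps+CDsP .
\end{equation}

\emph{The term $\beta\Phi$.} Choose $N_1=C_2$ and $\sigma=c_1/3$. We have $\cA\Phi=3\lambda-P$, $\partial_s\Phi=-F$ and $m\lambda\le1/\eps$. Thus (\ref{product}) and (\ref{sizes}) give
\begin{equation}\label{betaPhi}
\cA'(\beta\Phi)\le c_1\lambda s-\sigma sP-C_2(mP+|m''|\Phi)+\frac C\eps+C|F|+CDsP .
\end{equation}

\emph{The maximum principle.} Since $d(\gamma(t))\le d(x)+s+t$, it follows from (\ref{bdry}) that
$$
\frac F{2s}\le C_\Omega-\frac{c_\Omega}D\log\Big(1+\frac D{d(x)}\Big),
$$
and the same holds with $y$ in place of $x$. Also $B\ge2\psi\ge-2s\max|\psi'|$. So $F-B<0$ when either particle is close to $\partial\Omega$, and $F-B$ is bounded above by a multiple of $s$ everywhere. If $F-B$ is positive somewhere, it therefore attains a positive maximum at an interior point with $s>0$.

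At this point $\cA'F\le\cA'B$. Combining (\ref{AF}), (\ref{bG}) and (\ref{betaPhi}), we get
$$
0\le\cA'k-\sigma sP+C/\eps+C|F|+CDsP .
$$
Here $F>k\ge2\psi$, so $|F|\le2|\psi|+CDsP$. Moreover $2\psi'\le k'\le0$ by (\ref{psi}). Hence
\begin{align*}
\cA'k&\le k''+kk'+Cs|\psi'|\\
&=2(\psi''+2\psi\psi')+N_2m''+2(\psi\ell'+\psi'\ell)+\ell\ell'+Cs|\psi'| .
\end{align*}
Since $\psi\ell'+\psi'\ell\le-N_3(|\psi|+s|\psi'|)$, we conclude that
\begin{multline*}
0\le(2c_*\lambda-\sigma P)s+\frac{C_3}\eps-N_2|m''|+(C_3-2N_3)(|\psi|+s|\psi'|)\\
+(N_2+N_3)^2s+C_3DsP,
\end{multline*}
where $C_3$ is independent of $N_2$, $N_3$ and $C_*$.

Take $c_*=\sigma/8$ and $N_3=C_3$. Choose $N_2$ so that $C_3\le\sigma t/4+2N_2(1+t)^{-3}$ for all $t\ge0$. With $t=s/\eps$, this says that $C_3/\eps-N_2|m''|\le\sigma\lambda s/4$. As $\lambda\le P$, we are left with
$$
0\le(N_2+N_3)^2+(C_3D-\sigma/2)P .
$$
This is false for small $D_0$, because $P\ge cD^{-2}$. So (\ref{modulus}) holds.

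\emph{Verification of Condition \ref{A}.} For small $D_0$, the function
\begin{equation}\label{linear}
\psi(s)=-s\sqrt{c_*\lambda/2}
\end{equation}
satisfies (\ref{psi}). Dividing (\ref{modulus}) by $2s$ and letting $s\to0$, we see that Condition \ref{A} implies $\nabla^2w\le C_*\varphi g$. Let $\Theta(\Omega)$ be the least nonnegative number with $\nabla^2w\le\Theta\varphi g$. We have shown that $\Theta$ never lies in $(C_*,2C_*]$.

Given $\Omega=\{\varrho<0\}$, take a ball $B(o,r_0)\Subset\Omega$. The domains
$$
\Omega_t=\left\{(1-t)\varrho+t\left(\dist^2(\cdot,o)-r_0^2\right)<0\right\}\subset\Omega,\qquad0\le t\le1,
$$
form a smooth family of regular domains. By (\ref{bdry}) and the smooth dependence of $u$ on the domain, $\Theta(\Omega_t)$ is continuous. For the Euclidean ball, $\nabla^2w$ is negative definite. By rescaling and (\ref{bdry}), the same is true of $B(o,r_0)$ for small $r_0$. So $\Theta(\Omega_1)=0$, and hence $\Theta(\Omega)\le C_*$.
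\end{proof}

\section{Fundamental gap for domains of small diameter}\label{small}

The defect $C_*s\Phi$ in (\ref{modulus}) is unbounded, but it changes the resulting gap estimate only by a bounded amount. From now on $c,C$ may depend on $C_*$.

\begin{proposition}\label{Pgap}
Let $\Omega$ be regular and let $\psi$ satisfy (\ref{psi}). Suppose that $\chi\in C^2[0,D/2]$ satisfies
$$
\chi(0)=0,\quad\chi'(0)>0,\quad0\le s\chi'\le3\chi,\quad\chi''+2\psi\chi'\le-\Gamma_0\chi .
$$
Then $\Gamma(\Omega)\ge\Gamma_0-C_4$, where $C_4$ depends only on $M$.
\end{proposition}

\begin{proof}
Let $f$ be the quotient of a second eigenfunction by $u$. It is smooth on $\overline\Omega$, has zero normal derivative, and satisfies $\cL f=-\Gamma f$ \cite{SWYY}. Put $\zeta=2C_*\dist^2(\cdot,x_0)$ and $\Psi=\zeta^++\zeta^-$. The first inequality of (\ref{apriori}) gives $\cL\zeta\le C-4C_*\varphi$. Therefore
$$
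\cA\Psi\le C-4C_*\Phi,\qquad|\partial_s\Psi|\le Cs,\qquad|\xi_i\Psi|\le C .
$$

For $0<\alpha<1$ consider
$$
\frac{f(y)-f(x)}{\chi(s)^\alpha e^{\Psi}} .
$$
This function tends to zero on the diagonal, so it attains a positive maximum at distinct points of $\overline\Omega$. Neither point lies on $\partial\Omega$, since the outward derivative of $s$ is nonnegative there and that of $\zeta$ is positive. Applying $\cA$ at the maximum and using (\ref{twobody}) and (\ref{modulus}), we get
\begin{align*}
-\Gamma&\le\frac{\cA(\chi^\alpha e^\Psi)}{\chi^\alpha e^\Psi}\\
&\le\alpha\,\frac{\chi''+(F-T+2\partial_s\Psi)\chi'}\chi+\cA\Psi+(\partial_s\Psi)^2+\sum_i(\xi_i\Psi)^2\\
&\le-\alpha\Gamma_0+3C_*\Phi-4C_*\Phi+C .
\end{align*}
It remains to let $\alpha\to1$.
\end{proof}

We apply this twice. For $\psi$ as in (\ref{linear}) and $\chi=s$, we have $\Gamma_0=\sqrt{2c_*\lambda}$. Decreasing $D_0$ and using exhaustion, we obtain
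\begin{equation}\label{local}
\Gamma(\Omega)\ge c\sqrt\lambda\qquad\text{for every convex domain with }D\le D_0 .
\end{equation}

For the second application, let $\Omega$ be any convex domain with $D\le D_0$. Put $p=\pi/D$, $A=2(C_4+1)$, $\delta=A/(6p^2)$, $t=\sin ps$, and
$$
\psi=-p\tan ps-\frac A{2p}\sin2ps,\qquad\chi=t+\delta t^3,\qquad0\le s<D/2 .
$$
We may assume that $p^2\ge2\max(A,C_*)$. Then $\psi'\le-p^2+A\le-C_*$, and
$$
\psi'+\psi^2=-p^2+A-2A\cos2ps+\frac{A^2}{4p^2}\sin^22ps .
$$
Differentiating gives $\psi''+2\psi\psi'\le(8Ap^2+2A^2)s\le9Ap^2s$. So (\ref{psi}) holds if
$$
\lambda D^2\ge\Lambda_1:=9\pi^2A/c_* .
$$
Next, $0\le s\chi'\le3\chi$, and
\begin{align*}
\chi''+2\psi\chi'&=p^2(-3t+6\delta t-15\delta t^3)-2At(1-t^2)(1+3\delta t^2)\\
&\le-3p^2\chi-At\le-(3p^2+A/2)\chi .
\end{align*}
Relatively compact regular subdomains of $\Omega$ have smaller diameter and larger first eigenvalue, so Proposition \ref{Pgap} applies to them. By exhaustion,
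\begin{equation}\label{thin}
\Gamma(\Omega)\ge\frac{3\pi^2}{D^2}+1\qquad\text{if }D\le D_0\text{ and }\lambda D^2\ge\Lambda_1 .
\end{equation}

For the remaining domains we use a theorem of Amato, Bucur and Fragal\`a \cite{ABF}: every bounded open convex set in $\mathbb R^n$, $n\ge2$, satisfies the strict inequality $\Gamma>3\pi^2/D^2$. Suppose that there were convex domains with $D\to0$, $\lambda D^2\le\Lambda_1$ and $D^2\Gamma\le3\pi^2$. After rescaling to diameter one, Lemma \ref{Llimit} would give a Euclidean convex domain contradicting this theorem. Together with (\ref{thin}), this proves the following.

\begin{proposition}\label{Psmall}
There is $D_1=D_1(M)>0$ such that $\Gamma(\Omega)>3\pi^2/D^2$ for every convex domain with $D\le D_1$.
\end{proposition}

\section{Fundamental gap for general convex domains}\label{general}

For a long thin domain we must exclude two distant regions that carry states of nearly the same low energy. We do this by following the mass centers of local ground states.

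\begin{proposition}\label{Pglobal}
Every convex domain with sufficiently large $\lambda$ satisfies $\Gamma(\Omega)\ge c\sqrt\lambda$.
\end{proposition}

\begin{proof}
Exhausting $\Omega$ by the sets $\{d>\delta\}$, we may assume that $\overline\Omega$ contains a unique minimizing geodesic between any two of its points. It is then a compact contractible manifold with boundary. Fix a small $r=r(M)\le D_0/2$. Below, $o(1)$ refers to $\lambda\to\infty$ and is uniform in $\Omega$.

For $x\in\overline\Omega$ let $\mu(x)\ge\lambda$ and $u_x$ be the first eigenvalue and the positive $L^2$-normalized eigenfunction of $\Omega_x=\Omega\cap B(x,r)$. By (\ref{local}), $\Gamma(\Omega_x)\ge c\sqrt\lambda$. Let $\mathfrak m(x)\in\overline{\Omega_x}$ be the Riemannian mass center of $u_x^2$, that is, the unique minimizer of the mean squared distance \cite{Ka}. The map $\mathfrak m:\overline\Omega\to\overline\Omega$ is continuous by Lemma \ref{Llimit}.

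The gap bound is a Poincar\'e inequality for the density $u_x^2$. Applied to normal coordinates, it gives
\begin{equation}\label{conc}
\int\dist^2(\cdot,\mathfrak m(x))\,u_x^2\le C\lambda^{-1/2}.
\end{equation}

Suppose that $\mathfrak m(x)$ and $\mathfrak m(x')$ both lie in $B(x,r/2)\cap B(x',r/2)$. We claim that
\begin{equation}\label{stable}
\dist(\mathfrak m(x),\mathfrak m(x'))<r/100 .
\end{equation}
Let $\omega$ be a cutoff supported in $B(\mathfrak m(x),r/2)$ and equal to one on $B(\mathfrak m(x),r/4)$. Then $\omega u_x\in H_0^1(\Omega_{x'})$. By (\ref{conc}) and the identity
\begin{equation}\label{cutoff}
\int|\nabla(\omega u_x)|^2-\mu(x)\int\omega^2u_x^2=\int|\nabla\omega|^2u_x^2,
\end{equation}
its Rayleigh quotient is $\mu(x)+o(1)$. Interchanging $x$ and $x'$ shows that $\mu(x')-\mu(x)=o(1)$. The gap of $\Omega_{x'}$ now forces $\|u_x-u_{x'}\|_2=o(1)$, and (\ref{stable}) follows from (\ref{conc}).

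Call $x_1$ \emph{almost fixed} if $\dist(\mathfrak m(x_1),x_1)\le r/16$. On the connected set $\overline\Omega\cap\overline B(x_1,r/4)$, the continuous function $\dist(\mathfrak m(\cdot),\mathfrak m(x_1))$ omits the interval $[r/100,r/8]$ by (\ref{stable}). So it is less than $r/100$ throughout. On this set, $\mathfrak m$ is therefore homotopic to a constant through maps without fixed points on the relative boundary. Its fixed point index there is one.

In particular, the fixed points of $\mathfrak m$ form finitely many separated clusters of diameter less than $r/100$, each of index one. By the Lefschetz--Hopf theorem \cite{GD}, the sum of the indices is one, since $\overline\Omega$ is contractible. There is thus exactly one cluster; let $x_*$ be a point of it. Every almost fixed point lies within $r/16+r/50<r/8$ of $x_*$.

Choose functions $\omega_0,\dots,\omega_J$ with $\sum\omega_i^2=1$ and $\sum|\nabla\omega_i|^2\le C$ on $\overline\Omega$. We take $\omega_0$ supported in $B(x_*,r/2)$. For $i\ge1$ we take $\omega_i$ supported in $B(x_i,r/32)$, where $x_i\in\overline\Omega$ and $\dist(x_i,x_*)\ge r/8$.

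Let $\zeta\in H_0^1(\Omega)$ satisfy the single linear condition $\omega_0\zeta\perp u_{x_*}$. For $i\ge1$ the point $x_i$ is not almost fixed, so (\ref{conc}) gives $|\langle\omega_i\zeta,u_{x_i}\rangle|\le o(1)\|\omega_i\zeta\|_2$. The local gap bounds now yield
$$
\int|\nabla(\omega_i\zeta)|^2\ge(\lambda+c\sqrt\lambda)\int\omega_i^2\zeta^2,\qquad i=0,\dots,J .
$$
Summing gives $\int|\nabla\zeta|^2\ge(\lambda+c\sqrt\lambda-C)\int\zeta^2$. The max-min principle completes the proof.
\end{proof}

Choose $\Lambda$ so large that Proposition \ref{Pglobal} applies for $\lambda\ge\Lambda$ and gives $\Gamma>3\pi^2/D_1^2$. With Proposition \ref{Psmall}, this proves both inequalities of (\ref{main}) for $\lambda\ge\Lambda$. If $\lambda\le\Lambda$, then $D\ge c$ by (\ref{hardy}). Also $\Gamma\ge c$ by Lemma \ref{Llimit}, since a connected domain has a positive gap. We have proved the main result.

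\begin{theorem}\label{Tmain}
Let $M$ be a closed connected Riemannian manifold of dimension $n\ge2$ with positive sectional curvature. There are $c,\Lambda>0$, depending only on $M$, such that every convex domain $\Omega\subset M$ satisfies
$$
\lambda_2-\lambda_1\ge c\left(D^{-2}+\sqrt{\lambda_1}\right).
$$
If $\lambda_1\ge\Lambda$, in particular if the inradius of $\Omega$ is at most $(2\sqrt\Lambda)^{-1}$, then
$$
\lambda_2-\lambda_1>\frac{3\pi^2}{D^2}.
$$
\end{theorem}

\begin{remark}
The power of $\lambda_1$ is optimal. A lune of angle $\pi/k$ on the unit two-sphere has $\lambda_1=k(k+1)$ and $\Gamma=2(k+1)$.
\end{remark}

\section{Limits of the estimates}\label{limits}

The notation in each of the two subsections is local.

\subsection{Log-concavity on two-point homogeneous spaces}

On round spheres, the first eigenfunction of a convex domain is log-concave \cite{LW}. Whenever both multiplicities $q_1,q_2$ of \cite{Sh} are positive, the defect in (\ref{modulus}) cannot be omitted.

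\begin{theorem}\label{Tlog}
Let $M$ be $\mathbf P^k(\mathbb C)$ or $\mathbf P^k(\mathbb H)$ with $k\ge2$, or $\mathbf P^2(\mathbb Ca)$. There are smooth strictly convex domains in $M$, of arbitrarily small diameter, whose first eigenfunction is not log-concave.
\end{theorem}

\begin{proof}
Log-concavity passes to the limit under exhaustion, so it suffices to find a convex domain, not necessarily smooth.

\emph{The domain.} Normalize the curvature to lie in $[1,4]$. Let $S$ be a projective line. It is a totally geodesic sphere of curvature $4$ and dimension at least two, and reflection in $S$ is an isometry. Near $S$, let $\pi$ be the nearest point projection and let $r=\dist(\cdot,S)$. The Jacobi equation shows that $\nabla^2r$ equals $-\tan r$ on the parallel translate of $TS$. Its other eigenvalues on $\nabla r^\perp$ are $\cot r$ or $2\cot2r$.

Write the metric of $S$ as $dt^2+\cos^22t\,g_E$, where $E$ is an equator. Fix $o\in E$ and a small $r_0>0$, and put $\beta(\tau)=\dist^2(\tau,o)$ for $\tau\in E$. For large $N$ set
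$$
a=e^{-N},\qquad\delta=c_0N^{-1/2},\qquad h(t,\tau)=t(1+\delta\beta(\tau))-\tfrac12t^{1+1/N}-t^2 .
$$
In $B(o,4r_0)\cap\{t>0\}$ we have $0.4t\le h\le1.01t$ and $\partial_th\ge0.4$. Where $h\ge a$ we also have $t^{1/N}\ge1/4$.

On this last set consider $\nabla^2h+hg$. Its $tt$-entry is at most $-1/(8Nt)$, and its mixed entries are $O(\delta)$. Its remaining block is
$$
h-2\tan(2t)\,\partial_th+O(\delta t)\le-t/2 .
$$
For a small $c_0$ independent of $N$, it follows that $\nabla^2h+hg<0$ there.

Fix $N$, and for small $\eps$ put $\varrho=\sqrt{a^2+r^2/\eps^2}-h\circ\pi$ over $\{t>0\}$. Along $S$, the Hessian of $h\circ\pi$ is that of $h$, extended by zero. So on $B(o,4r_0)\cap\{\varrho\le0\}$, up to an error $O(\eps)$, the Hessian of $\varrho$ is at least $-(\nabla^2h+hg)$ in the directions of $S$ and at least $c_N\eps^{-2}$ in the normal directions. It is therefore positive definite.

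Let $\Omega_\eps$ be the component of $B(o,4r_0)\cap\{\varrho<0\}$ containing
$$
\Pi=\{5a\le t\le r_0,\ \dist(\tau,o)\le2r_0\}\subset S .
$$
The set of pairs of its points whose segment lies in $\Omega_\eps$ is open. It is also closed, because $\varrho$ is convex along a limiting segment. Hence $\Omega_\eps$ is convex.

\emph{The limiting equation.} Suppose that $w_\eps=\log u_\eps$ is concave for all small $\eps$. By reflection symmetry, it attains its maximum over each normal fibre on $S$. Let $j^2$ be the first eigenvalue of the unit ball of the normal space.

Since $|\nabla w_\eps|\le C/d$, a subsequence of the functions $-\eps w_\eps/j$, modified by constants, converges on $\Omega_\eps\cap S$ to a convex function $\phi$. We may assume that $\eps^2\lambda_1\to j^2\mu$. Here $0\le\mu\le C$, and from now on constants are independent of $N$.

Let $z$ be a point of differentiability of $\phi$. By convexity, the gradients of the approximating functions at points tending to $z$ converge to $\nabla\phi(z)$. Magnify $u_\eps/u_\eps(z)$ about $z$ by the factor $1/\eps$. These functions are locally bounded, and subconverge to a positive log-concave Dirichlet solution of $\Delta v+j^2\mu v=0$ in a cylinder with axis $T_zS$ and radius $\sqrt{h(z)^2-a^2}$.

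On the axis, $\log v$ is affine with gradient $-j\nabla\phi(z)$. By concavity, the same holds on every parallel affine subspace in the cylinder. Separating variables gives
\begin{equation}\label{eikonal}
|\nabla\phi|^2=\frac1{h^2-a^2}-\mu\qquad\text{almost everywhere}.
\end{equation}

\emph{The contradiction.} By (\ref{eikonal}), $|\nabla\phi|\le C/t$ on $\Pi$. Consider a point with $10a\le t\le r_0$ and $\dist(\tau,o)\le r_0$. A geodesic of length $r_0/2$ starting there orthogonally to $\partial_t$ stays in the part of $\Pi$ above height $t/2$. The oscillation of $\phi$ on this part is at most $C|\log t|$. By convexity, the component of $\nabla\phi$ orthogonal to $\partial_t$ is thus at most $C|\log t|$ in norm.

Also $\partial_t\phi\le C$, since $\partial_t\phi$ increases with $t$. Hence (\ref{eikonal}) gives
$$
\partial_t\phi=-\frac1h+O\Big(1+\frac{a^2}{t^3}\Big).
$$
Choose $\tau_\pm\in E$ symmetric about $o$ and at distance $r_0$ from it. Integration gives
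\begin{align*}
\phi(10a,o)-\phi(10a,\tau_\pm)&\ge\int_{10a}^{r_0}\Big(\frac1{h(t,o)}-\frac1{h(t,\tau_\pm)}\Big)dt-C\\
&\ge c\,\delta N-C=c\,c_0\sqrt N-C .
\end{align*}
The midpoint of the points $(10a,\tau_\pm)$ is $(t',o)$ with $10a\le t'\le20a$, and $|\phi(t',o)-\phi(10a,o)|\le C$. For large $N$ this contradicts the convexity of $\phi$.
\end{proof}

\subsection{Dependence of the gap on the manifold}

As in \cite{BC,KN}, we produce a small gap in a thin domain whose cross-sections have a larger first eigenvalue in the middle than on either side. In dimensions three and higher this is compatible with positive curvature.

\begin{theorem}\label{Tdep}
For every $n\ge3$ there are metrics of positive sectional curvature on $\mathbf S^n$ and convex domains in them for which $D^2\Gamma$ is arbitrarily small.
\end{theorem}

\begin{proof}
\emph{The metric.} Let $J(r)$ and $\mu_0$ be the first eigenfunction and eigenvalue of the unit ball of $\mathbb R^{n-1}$, normalized by $\int_0^1J^2r^{n-2}dr=1$. Put
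$$
E=(J'^2+\mu_0J^2)r^{n-2},\qquad f=\sqrt{1+r^2}.
$$
Since $E'=(n-2)r^{n-3}(\mu_0J^2-J'^2)$, we have
$$
(f'E)'(1)=J'(1)^2\big(f''(1)-(n-2)f'(1)\big)<0 .
$$
Choose a smooth positive radial function $h$, concentrated near $r=1$, such that $\int_0^1h(f'E)'dr<0$ and $rf'h$ attains its maximum $\kappa_0$ at $r=1$. Integrating by parts, we find $\kappa>\kappa_0$ with
$$
I:=\kappa E(1)-\int_0^1f'h'E\,dr<0 .
$$

We choose small parameters $\delta,t_0,\eps$, in this order. The function $\Psi(t,y)=f(|y|)+t^2h(|y|)$ has positive definite Hessian on the convex set
$$
\Pi=\{|t|\le3t_0,\ |y|\le2\}\subset\mathbb R\times\mathbb R^{n-1}.
$$
The graph $(t,\eps y,\eps\delta\Psi)$ over $\Pi$ has positive definite second fundamental form and meets each tangent hyperplane in a single point. Such a compact hypersurface extends to a smooth closed hypersurface of positive curvature in $\mathbb R^{n+1}$ \cite{Gh}. We take the induced metric, which on $\Pi$ is
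$$
dt^2+\eps^2\left(|dy|^2+\delta^2d\Psi^2\right).
$$
With $v=(\dot t,\dot y)$, its geodesic equation is
\begin{equation}\label{geod}
(\ddot t,\ddot y)=-\frac{\delta^2\,\partial^2\Psi(v,v)}{1+\delta^2|\nabla_y\Psi|^2+\eps^2\delta^2\Psi_t^2}\,(\eps^2\Psi_t,\nabla_y\Psi).
\end{equation}

\emph{The domain.} Let $k(t)$ be smooth, even and convex, with $k=0$ on $[-t_0,t_0]$ and $k(2t_0)>1$. Put
$$
\varrho=\tfrac12|y|^2+\delta^2\kappa t^2+k(t),\qquad\Omega=\{\varrho<\tfrac12\}.
$$
At $t=0$, equation (\ref{geod}) gives
$$
\ddot\varrho\ge(1-C\delta^2)|\dot y|^2+2\delta^2(\kappa-\kappa_0)\dot t^2 .
$$
Hence $\varrho$ is strictly convex on $\Pi$ when $t_0$, and then $\eps$, are small.

Consider a minimizing geodesic between two points of $\Omega$, parametrized by $[0,1]$, with coordinate increments $t_1,y_1$. Comparing its energy with that of the coordinate segment gives
$$
\int_0^1\left(|\dot t-t_1|^2+\eps^2|\dot y-y_1|^2\right)\le C\eps^2\delta^2 .
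$$
So it stays in $\Pi$, and hence in $\Omega$. By (\ref{geod}), its coordinate velocity is bounded. The difference $z$ of two such geodesics with common ends satisfies $|\ddot z|\le C\delta^2(|z|+|\dot z|)$ and $z(0)=z(1)=0$, so it vanishes. Thus $\Omega$ is convex, and its diameter stays bounded as $\eps\to0$.

\emph{The gap.} For $|t|\le t_0$, the cross-section of $\Omega$ is the ball $|y|^2<1-2\delta^2\kappa t^2$ with metric
$$
\eps^2\big((1+\delta^2\Psi_r^2)dr^2+r^2g_{\mathbf S^{n-2}}\big).
$$
Denote its first eigenvalue by $\eps^{-2}\mu(t)$. Differentiating the radial Rayleigh quotient with respect to $t^2$ gives
$$
\mu(t)=\mu(0)+\delta^2t^2\big(I+O(\delta^2)\big)+O(t^4).
$$
Since $I<0$, there are $t_2,c>0$, independent of $\eps$, such that $\mu(t)\ge\mu(t_0)+2c$ for $|t|\le2t_2$. Test functions supported near $t=t_0$ show that $\eps^2\lambda_1\le\mu(t_0)+o(1)$ as $\eps\to0$.

Let $u$ be the $L^2$-normalized first eigenfunction. Let $\omega(t)$ be a cutoff supported in $[-2t_2,2t_2]$ and equal to one on $[-t_2,t_2]$. The volume form differs from the product of $dt$ and the cross-sectional volume form by a factor $1+O(\eps^2)$. Using the identity (\ref{cutoff}) and estimating on each cross-section, we get
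$$
c\,\eps^{-2}\int\omega^2u^2\le\int|\nabla(\omega u)|^2-\lambda_1\int\omega^2u^2=\int|\nabla\omega|^2u^2\le C .
$$
Finally, take a smooth odd function $\chi(t)$ equal to one for $t\ge t_2$. By symmetry $\chi u\perp u$, and therefore
$$
\Gamma(\Omega)\le\frac{\int|\nabla\chi|^2u^2}{\int\chi^2u^2}\le C\eps^2 .\qedhere
$$
\end{proof}

\end{document}
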